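\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,theorem}
\usepackage[T1]{fontenc}

\theoremstyle{change}
{\theorembodyfont{\itshape}
\newtheorem{thm}{Theorem.}[section]
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{defi}[thm]{Definition.}
\newtheorem{rem}[thm]{Remark.}
\newtheorem{prop}[thm]{Proposition.}}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{{\overline{\QQ}}}
\newcommand{\Zbar}{{\overline{\ZZ}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGaL}{\mathrm{P}\Gamma\mathrm{L}}
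\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hspace*{.5cm}\hfill$\Box$\medskip}

\title{On Hilbert Modular Forms, Explicit Densities\\ and the Inverse Galois Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dieulefait and Wiese proved that, for each $n$, the group $\PSL_2(\FF_{\ell^n})$ is a Galois group over~$\QQ$ for a set of primes $\ell$ of positive density. We prove the same for all subgroups of its automorphism group $\PGaL_2(\FF_{\ell^n})$ at once. For the simple group itself we show that the density is at least $cn^{-8}$, and that a polynomial bound persists when only one prime other than~$\ell$ may ramify. The main construction produces Hilbert newforms without complex multiplication on which an automorphism of the coefficients acts like a prescribed automorphism of the base field.
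\end{abstract}

\section{Introduction}

It is an open problem whether all the groups $\PSL_2(\FF_{\ell^n})$ are Galois groups over~$\QQ$. This article concerns the \emph{horizontal direction} of the problem, in which $n$ is fixed and the prime $\ell$ varies.

For small $n$ much is known. Zywina settled the case $n=1$ in \cite{Zy1} and treated two thirds of the primes for $n=3$ in~\cite{Zy2}. For $n=2$, Dieulefait and Vila \cite{DV} reached the density $1-2^{-10}$. Wiese \cite{Wi} showed that Maeda's conjecture gives density one, for $\PSL_2$ if $n$ is even and for $\PGL_2$ if $n$ is odd. The computer verifications of that conjecture thus yield good densities for finitely many~$n$.

For arbitrary $n$, the unconditional result is Theorem~1.1 of Dieulefait and Wiese~\cite{DW}, later carried over to symplectic groups in~\cite{ADSW}. It realizes $\PSL_2(\FF_{\ell^n})$, and for odd $n$ also $\PGL_2(\FF_{\ell^n})$, for a set of primes $\ell$ of unspecified positive density. Two or three auxiliary primes are allowed to ramify; for even $n$ the authors remark that one is enough. We strengthen this theorem with respect to the groups, the density and the ramification.

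\begin{thm}\label{thm:main}
Let $n\ge1$ be an integer.
\begin{enumerate}[(a)]
\item There is a set of primes $\ell$ of positive density for which every subgroup of $\PGaL_2(\FF_{\ell^n})$ is a Galois group over~$\QQ$.
\item The primes $\ell$ for which $\PSL_2(\FF_{\ell^n})$ is a Galois group over $\QQ$ have lower density at least $cn^{-8}$, where $c>0$ is an absolute constant. If $n$ is odd, the lower density is at least $1/(16n^5)$.
\item Let $q\equiv 1+4n \bmod 8n$ be a prime and let $G$ be either $\PSL_2$ or $\PGL_2$. The primes $\ell$ for which $G(\FF_{\ell^n})$ is the Galois group of a number field unramified outside $\{\ell,q,\infty\}$ have lower density at least $1/(4nq^3)$. For the least such $q$ this is $\gg n^{-16}$.
\end{enumerate}
\end{thm}

Part (a) covers every almost simple group with socle $\PSL_2(\FF_{\ell^n})$. Among these are $\PGL_2(\FF_{\ell^n})$ for even~$n$, the extensions by field automorphisms, and the nonsplit extensions.

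Field automorphisms arise from Hilbert newforms whose conjugates under the Galois group of the base field are also conjugates under the Galois group of the coefficients. This symmetry was observed by Gross in work of Demb\'el\'e \cite{De1} and was studied further in~\cite{De2}. Van Bommel, Costa, Elkies, Keller, Schiavone and Voight \cite{B+} turned it into a criterion for realizing split extensions. With forms found by computer they obtained, for instance, $\PSL_2(\FF_{16})\rtimes C_2$. We prove in Theorem~\ref{thm:forms} that such forms without complex multiplication (CM) exist over cyclic fields of every degree, with enough control of the nebentype to reach the nonsplit extensions as well. We first construct a CM form with the symmetry. We then raise its level in such a way that the new form has no CM and is unique, so that it inherits the symmetry.

Parts (b) and (c) use only elliptic modular forms. As in \cite{DW}, ramification forces roots of unity into the coefficient field. The argument of \cite{DW} then exhibits one conjugacy class in the normal closure of that field, which for a field of degree $D$ gives the bound $1/D!$ for the density. Lemma~\ref{lem:density} replaces this by $1/D$.

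We do not obtain density one; see Remark~\ref{rem:open}.

\subsection*{Notation}

We fix $\Qbar\subset\mathbb{C}$, with ring of integers $\Zbar$, and write $\mu_M$ for the $M$-th roots of unity. For a number field $K$ we put $G_K=\Gal(\Qbar/K)$. For a prime $v$ of $K$ we write $G_v\supset I_v$ for decomposition and inertia groups, $\Frob_v$ for an arithmetic Frobenius and $\Nm v$ for the norm. Homomorphisms and cocycles on Galois groups are continuous. A homomorphism on $G_\QQ$ is \emph{even} if it kills complex conjugation. `Almost all' means all but finitely many, and $\varphi$ is Euler's function.

Let $\Phi$ be the automorphism $x\mapsto x^\ell$ of $\FF_{\ell^d}$, so that $\PGaL_2(\FF_{\ell^d})=\PGL_2(\FF_{\ell^d})\rtimes\langle\Phi\rangle$. For odd $\ell$ the homomorphism
$$\out:\PGaL_2(\FF_{\ell^d})\to\ZZ/2\times\ZZ/d,\qquad x\Phi^i\mapsto(\det x \text{ modulo squares},\ i)$$
is surjective with kernel $\PSL_2(\FF_{\ell^d})$.

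\section{Conjugates and twists of newforms}

Let $K$ be a totally real field, possibly $\QQ$. By a \emph{newform} over $K$ we mean a cuspidal Hilbert newform $f$ of parallel \emph{odd} weight $k\ge3$. We denote its Hecke eigenvalues by $a_v(f)$ and its nebentype by $\omega_f$. We view $\omega_f$ as a totally odd character of $G_K$ of finite order.

For each maximal ideal $\lambda\mid\ell$ of $\Zbar$ there is an irreducible representation $\rho_{f,\lambda}:G_K\to\GL_2(\Qbar_\ell)$ with the following properties (\cite{Ca}, \cite{Ta1}). If $v$ divides neither $\ell$ nor the level, then $\rho_{f,\lambda}$ is unramified at $v$ and $\Frob_v$ has characteristic polynomial
$$X^2-a_v(f)X+\omega_f(v)\,\Nm v^{k-1}.$$
At every $v\nmid\ell$ it is compatible with the local Langlands correspondence. We write $\rhobar_{f,\lambda}$ for its semisimplified reduction. The form has \emph{CM} if $\rho_{f,\lambda}\cong\rho_{f,\lambda}\otimes\xi$ for a character $\xi\ne1$, which is then quadratic.

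For $v$ prime to the level put
$$b_v(f)=\frac{a_v(f)^2}{\omega_f(v)\,\Nm v^{k-1}}.$$
Let $\QQ_f$ be the number field generated by the $a_v(f)$ and $\omega_f(v)$, and $F_f$ the subfield generated by the $b_v(f)$. For $\sigma\in G_\QQ$ there is a newform $\sigma f$ of the same weight and level with eigenvalues $\sigma(a_v(f))$ and nebentype $\sigma\circ\omega_f$ (see \cite{Sh}).

\begin{lem}\label{lem:twist}
If $\sigma$ fixes $F_f$ pointwise, then $\sigma f$ is a twist of $f$ by a character of finite order.
\end{lem}

\pf
The trace of $\Frob_v$ in the three-dimensional adjoint representation is $b_v(f)-1$. Hence the adjoint representations of $f$ and $\sigma f$ are isomorphic, and therefore conjugate in $\mathrm{O}_3=\PGL_2\times\{\pm1\}$. So $\rho_{\sigma f,\lambda}\cong\rho_{f,\lambda}\otimes\xi$ for some $\xi$, and $\xi^2=\omega_{\sigma f}/\omega_f$ has finite order.
\qed

\begin{defi}\label{defi:equi}
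Let $\sigma\in G_\QQ$, let $\kappa:G_\QQ\to\ZZ/d$ be an even homomorphism, not necessarily surjective, and let $K$ be the fixed field of its kernel. A newform $f$ over $K$ is called \emph{$(\sigma,\kappa)$-equivariant} if the following hold.
\begin{enumerate}
\item[(E1)] If $\gamma\in G_\QQ$ and $i\equiv\kappa(\gamma)\bmod d$, then $a_{\gamma v}(f)=\sigma^i(a_v(f))$ for almost all $v$.
\item[(E2)] If $\sigma^i$ fixes $F_f$ pointwise, then $d\mid i$.
\end{enumerate}
\end{defi}

The traces determine $\rho_{f,\lambda}$. So (E1) also gives $\omega_f(\gamma v)=\sigma^i(\omega_f(v))$, and it shows that $\sigma^d$ fixes $\QQ_f$ pointwise.

\section{On the residual representations of equivariant forms}

In this section we attach Galois extensions of $\QQ$ to an equivariant form. We start from the large image theorem.

\begin{thm}[Ribet, Dimitrov]\label{thm:big}
Let $f$ be a newform without CM. For almost all $\ell$ and all $\lambda\mid\ell$, the projective image of $\rhobar_{f,\lambda}$ is conjugate in $\PGL_2(\overline{\FF}_\ell)$ to $\PSL_2(\FF')$ or $\PGL_2(\FF')$ for some finite field $\FF'$ of characteristic~$\ell$.
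\end{thm}

\pf
See \cite{Ri} for $K=\QQ$ and \cite{Di}, Proposition~0.1, in general.
\qed

For a number field $F$ and $\sigma\in G_\QQ$, let $F_\sigma$ be the compositum of the fields $\sigma^i(F)$, $i\in\ZZ$. Let $\cP(F,\sigma)$ be the set of primes $\ell$, unramified in $F$, such that the Frobenius of some maximal ideal $\lambda\mid\ell$ of $\Zbar$ agrees with $\sigma$ on $F_\sigma$. For such a $\lambda$ we have
\begin{equation}\label{eq:frob}
\sigma^i(x)\equiv x^{\ell^i}\bmod\lambda\qquad\text{for all $i\ge0$ and all $\ell$-integral $x\in F$.}
\end{equation}
Enlarging $F$ can only shrink $\cP(F,\sigma)$. For $\sigma=1$ the next lemma is the classical bound for the density of primes having a factor of degree one.

\begin{lem}\label{lem:density}
The density of $\cP(F,\sigma)$ is at least $1/[F:\QQ]$.
\end{lem}

\pf
Let $\Gamma$ be the Galois group of the normal closure of $F$, and $H$ the subgroup fixing $F_\sigma$. Then $\sigma$ normalizes $H$. By Chebotarev's theorem, the density is the proportion of elements of $\Gamma$ with a conjugate in $\sigma H$.

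Consider the pairs $(g,yH)\in\Gamma\times\Gamma/H$ with $y^{-1}gy\in\sigma H$. There are $|\Gamma|$ of them. For such a pair $gy=y\sigma$ on $F_\sigma$, so $y\sigma^i=g^iy$ on $F$ for all $i$. Thus $g$ and the embedding $y|_F$ determine $yH$. Each $g$ therefore occurs in at most $[F:\QQ]$ pairs, and at least $|\Gamma|/[F:\QQ]$ elements $g$ occur.
\qed

The extension of the representation in the next proposition is the projective version of the descent in \cite{B+}. What we add is the computation of its class modulo $\PSL_2$ from the nebentype.

\begin{prop}\label{prop:descent}
Let $f$ be a $(\sigma,\kappa)$-equivariant newform without CM, where $\kappa:G_\QQ\to\ZZ/d$. Let $M,u\ge1$ be integers such that $\sigma$ acts on $\mu_{2M}$ as the $u$-th power and $M\mid u^d-1$. Suppose that $\omega_f$ is the restriction to $G_K$ of a continuous map $w:G_\QQ\to\mu_M$ satisfying
\begin{equation}\label{eq:cocycle}
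w(\gamma\gamma')=w(\gamma)\,w(\gamma')^{u^{\kappa(\gamma)}}.
\end{equation}
Define the homomorphism $\eta:G_\QQ\to\ZZ/2$ by $(-1)^\eta=w^{(u^d-1)/2}$.

Then for almost all $\ell\in\cP(\QQ_f(\mu_{2M}),\sigma)$ there is a homomorphism
$$r:G_\QQ\to\PGaL_2(\FF_{\ell^d})$$
whose image contains $\PSL_2(\FF_{\ell^d})$ and which satisfies $\out\circ r=(\eta,\kappa)$. Its restriction to $G_K$ is the projectivization of $\rhobar_{f,\lambda}$ for some $\lambda\mid\ell$.
\end{prop}

\pf
Take $\ell$ large and $\lambda$ as in \eqref{eq:frob}. Then $\ell\equiv u\bmod 2M$. Put $\FF=\FF_{\ell^d}$ and $\rhobar=\rhobar_{f,\lambda}$. Since $\sigma^d$ fixes $\QQ_f$, the characteristic polynomials of $\rhobar$ have coefficients in $\FF$. As $\rhobar$ is absolutely irreducible, we may assume that it takes values in $\GL_2(\FF)$.

The field $\FF'$ of Theorem~\ref{thm:big} is generated by the values of $\mathrm{tr}^2/\det$, so $\FF'\subseteq\FF$. By (E2), for each $0<i<d$ there is a prime $v$ with $\sigma^i(b_v(f))\neq b_v(f)$. For large $\ell$ these finitely many inequalities persist modulo $\lambda$, and \eqref{eq:frob} gives $\FF'=\FF$. The projective image therefore has index at most $2$ in $\PGL_2(\FF)$, and so contains $\PSL_2(\FF)$.

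Let $\gamma\in G_\QQ$. By (E1) and \eqref{eq:frob}, the representations $g\mapsto\rhobar(\gamma g\gamma^{-1})$ and $\Phi^{\kappa(\gamma)}\circ\rhobar$ have the same characteristic polynomials. Hence there is a semilinear map $X_\gamma=x_\gamma\Phi^{\kappa(\gamma)}$, with $x_\gamma\in\GL_2(\FF)$ unique up to scalars, such that
$$\rhobar(\gamma g\gamma^{-1})=X_\gamma\,\rhobar(g)\,X_\gamma^{-1}\qquad(g\in G_K).$$
Let $r(\gamma)$ be the class of $X_\gamma$. By uniqueness, $r$ is a homomorphism extending the projectivization of $\rhobar$. The second component of $\out\circ r$ is $\kappa$.

For the first component, let $\chi_\ell$ be the mod $\ell$ cyclotomic character and put $W=(w\bmod\lambda)\,\chi_\ell^{k-1}$. This is a cocycle $G_\QQ\to\FF^\times$ for the action through $\Phi^\kappa$, and it extends $\det\rhobar$. Since $k$ is odd and $(\ell^d-1)/2\equiv(u^d-1)/2\bmod M$, Euler's criterion shows that the class of $W$ modulo squares is $\eta$. In particular the first component of $\out\circ r$ equals $\eta$ on $G_K$.

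It remains to check this for one $\gamma$ generating $\Gal(K/\QQ)$. Let $m=[K:\QQ]$ and let $\FF_0$ be the fixed field of $\Phi^{\kappa(\gamma)}$, so that $[\FF:\FF_0]=m$. We have $X_\gamma^m=c\,\rhobar(\gamma^m)$ with $c\in\FF^\times$. Both $X_\gamma^m$ and $\rhobar(\gamma^m)$ commute with $X_\gamma$, so $c\in\FF_0$. Taking determinants gives
$$\Nm_{\FF/\FF_0}(\det x_\gamma)=c^2\,W(\gamma^m)=c^2\,\Nm_{\FF/\FF_0}(W(\gamma)).$$
The norm induces an isomorphism on square classes. Hence $\det x_\gamma/W(\gamma)$ is a square, as required.
\qed

\section{Newforms with primitive nebentype}

In this section $K=\QQ$ and $\kappa=0$. Let $\chi=\prod_{p\mid N}\chi_p$ be an odd primitive Dirichlet character of conductor $N$, and let $k\ge3$ be odd. The space $S_k(N,\chi)$ of cusp forms has a basis of newforms. If $N$ is even or $k\equiv1\bmod3$, the elliptic terms in the formula of Cohen and Oesterl\'e \cite{CO} vanish, and it reads
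\begin{equation}\label{eq:dim}
\dim S_k(N,\chi)=\frac{k-1}{12}\,N\prod_{p\mid N}\Big(1+\frac1p\Big)-\frac12\prod_{p\mid N}2.
\end{equation}

\begin{prop}\label{prop:primitive}
Let $M$ be the order of $\chi$ and $M_p$ that of $\chi_p$, and assume $D:=\dim S_k(N,\chi)>0$. Let $u\geq1$ be prime to $M$ and of order $n$ modulo $M$. Assume that for no $p\mid N$ is $-1$ congruent to a power of $u$ modulo $M_p$. Suppose that
\begin{enumerate}[(i)]
\item $u^n\equiv1\bmod 2M$ and $G=\PSL_2$, or
\item $u^n\not\equiv1\bmod 2M$, the dimension $D$ is odd, and $G=\PGL_2$.
\end{enumerate}
Then the primes $\ell$ for which $G(\FF_{\ell^n})$ is the Galois group of a number field unramified outside $N\ell\infty$ have lower density at least $1/(\varphi(2M)D)$.
\end{prop}

\pf
Note that $M$ is even. Choose $\tau\in G_\QQ$ acting on $\mu_{2M}$ as the $u$-th power. Then $\tau^n$ permutes the $D$ newforms in $S_k(N,\chi)$. Let $f$ lie in an orbit of length $j$; in case (ii) we choose the orbit so that $j$ is odd. Since $\tau^if$ has nebentype $\chi^{u^i}$, the orbit of $f$ under $\tau$ has length $nj$.

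We claim that if $\tau^if$ is the twist of $f$ by a Dirichlet character $\xi$, then $\xi=1$. Clearly $\xi$ is unramified outside $N$. Let $p\mid N$. Because $\chi$ is primitive, $\rho_{f,\lambda}|_{I_p}\cong1\oplus\chi_p$ for $\lambda\nmid p$. Hence
$$\{\xi_p,\ \xi_p\chi_p\}=\{1,\ \chi_p^{u^i}\}.$$
If $\xi_p\ne1$, then $\chi_p^{u^i}=\xi_p=\chi_p^{-1}$, contrary to our assumption. So $\xi$ is unramified at every prime, and the claim follows.

The case $i=0$ shows that $f$ has no CM. Put $\sigma=\tau^j$. Then $\sigma^nf=f$. If $\sigma^i$ fixes $F_f$, then $\sigma^if=f$ by Lemma~\ref{lem:twist} and the claim, so $n\mid i$. Thus $f$ is $(\sigma,0)$-equivariant with $d=n$.

Apply Proposition~\ref{prop:descent} with $w=\chi$ and with $u^j$ in place of $u$. The homomorphism $\eta$ vanishes if and only if $u^{nj}\equiv1\bmod2M$. This holds in case (i). In case (ii) we have $u^{nj}\equiv(1+M)^j\equiv1+M\bmod 2M$. So the projective image is $G(\FF_{\ell^n})$ for almost all $\ell\in\cP(\QQ_f(\mu_{2M}),\sigma)$.

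Finally, $G_{\QQ(\mu_{2M})}$ permutes the $D$ newforms, whence $[\QQ_f(\mu_{2M}):\QQ]\le\varphi(2M)D$. We conclude by Lemma~\ref{lem:density}.
\qed

\section{Construction of equivariant CM forms}\label{sec:cm}

We now prepare the proof of Theorem~\ref{thm:main}(a). Fix $n$. In this section and the next we put
$$u=45,\qquad M_0=u^n-1,\qquad L_0=\QQ(\sqrt{-11}),$$
and we let $\epsilon$ be the quadratic character of $L_0$. We shall use that $u\equiv1\bmod44$, that $L_0$ has class number one and unit group $\{\pm1\}$, and that $2$ is inert in $L_0$.

Choose primes $t\equiv1\bmod 2nM_0$ and $t'\equiv1\bmod 2nM_0t$. Both split in $L_0$. Choose surjective homomorphisms $\iota,\iota':G_\QQ\to\ZZ/nM_0$ factoring through the Galois groups of $\QQ(\mu_t)$ and $\QQ(\mu_{t'})$, respectively. They are even, and modulo $2$ they cut out $\QQ(\sqrt t)$ and $\QQ(\sqrt{t'})$.

\begin{defi}
Let $d\mid n$. A homomorphism $(\eta,\kappa):G_\QQ\to\ZZ/2\times\ZZ/d$ is called \emph{admissible} if $\kappa=a\iota\bmod d$ for some integer $a$, and $\eta$ is one of $0$, $\iota\bmod2$ and $\iota'\bmod2$.
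\end{defi}

There are finitely many admissible pairs. Fix one, let $K$ be the field cut out by $\kappa$, and put $L=KL_0$ and $M=u^d-1$. Let $A$ be the group $\mu_M$ with the action $\gamma\cdot x=x^{u^{\kappa(\gamma)}}$ of $G_\QQ$, and let $A^2$ be its subgroup of squares. Let $J=A\times A$, where $\gamma$ acts on both factors and, if $\epsilon(\gamma)=-1$, also interchanges them. The map
$$\pi:J\to A/A^2=\ZZ/2,\qquad (x,y)\mapsto xy$$
is $G_\QQ$-equivariant, and $G_L$ acts trivially on $J$.

\begin{lem}\label{lem:cocycle}
There is a cocycle $z=(z_1,z_2):G_\QQ\to J$ such that $\pi\circ z=\eta$ and the image of the character $z_1/z_2$ of $G_L$ contains $A^2$.
\end{lem}

\pf
Let $A'$ and $J'$ be the $2$-primary parts of $A$ and $J$. Let $\zeta$ generate $A'$, and let $B$ be the kernel of $\pi$ on $J'$. We first lift $\eta$ to a cocycle with values in $J'$. The obstruction lies in $H^2(\QQ,B)$, and it vanishes locally for the following reasons.
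\begin{itemize}
\item At $\infty$ and at $11$, the restriction of $\eta$ is zero.
\item At a prime not dividing $11tt'$, both $\eta$ and $J'$ are unramified, and $H^2(\widehat{\ZZ},B)=0$.
\item At $t'$, both $\iota$ and $\epsilon$ are locally trivial. So either $\eta$ is locally zero, or $\eta=\iota'\bmod 2$ and $(\zeta^{\iota'},1)$ is a local lift.
\item At $t$, both $\iota'\bmod2$ and $\epsilon$ are locally trivial, so we may assume $\eta=\iota\bmod2$. The order of $A'\rtimes\ZZ/d$ divides $nM_0$. Hence $\gamma\mapsto(\zeta,a)^{\iota(\gamma)}=(y(\gamma),\kappa(\gamma))$ is a well defined homomorphism to this group. Then $y$ is a cocycle which reduces to $\eta$ modulo squares, and $(y,1)$ is a local lift.
\end{itemize}

Put $B^*=\mathrm{Hom}(B,\Qbar^\times)$. By Poitou--Tate duality (\cite{NSW}, (8.6.7)), the obstruction vanishes provided that every locally trivial class in $H^1(\QQ,B^*)$ is zero. The action on $B^*$ factors through
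$$(\epsilon,\ \chi_{\mathrm{cyc}}\,u^{-\kappa}):G_\QQ\to\{\pm1\}\times(\ZZ/|A'|)^\times,$$
where $\chi_{\mathrm{cyc}}$ is the cyclotomic character. This map is already surjective on the decomposition group at $2$, since $\epsilon$ and $\kappa$ are unramified at $2$ and $2$ is inert in $L_0$. So, if $F$ is the field cut out by $B^*$, the group $\Gal(F/\QQ)$ equals its decomposition group at~$2$. A locally trivial class vanishes on $G_F$ by Chebotarev's theorem, so it is inflated from $\Gal(F/\QQ)$. It is trivial at $2$, and inflation is injective, so it is zero. We obtain a cocycle $z':G_\QQ\to J'$ with $\pi\circ z'=\eta$.

Next choose a prime $s\equiv1\bmod M$ which splits completely in $L$ and at which $z'$ is unramified. Let $\fs\mid s$ be a prime of $L$. As $s$ is odd, the Grunwald--Wang theorem (\cite{NSW}, \S9.2) provides a character $\theta:G_L\to A$ with $\theta(I_\fs)=A$ which is unramified at the other primes above $s$. Let the cocycle $z''$ represent the corestriction of $(\theta,1)\in H^1(L,J)$ to $\QQ$. Its restriction to $G_L$ is the product of the $\Gal(L/\QQ)$-conjugates of $(\theta,1)$, so on $I_\fs$ it equals $(\theta,1)$. The cocycle $z=z'\,(z'')^2$ has both required properties.
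\qed

\begin{prop}\label{prop:cm}
There is a newform $f_0$ of weight $3$ over $K$, induced from a Hecke character of $L$, with the following properties.
\begin{enumerate}[(a)]
\item The nebentype of $f_0$ is the restriction of a map $w:G_\QQ\to\mu_M$ satisfying \eqref{eq:cocycle} and $w^{M/2}=(-1)^\eta$.
\item There is a prime $v_0$ of $K$, split in $L$ and prime to the level, such that $b_{v_0}(f_0)\in\QQ(\mu_M)$ and the following holds. For every $\sigma\in G_\QQ$ acting on $\mu_M$ as the $u$-th power, $f_0$ satisfies (E1) and the numbers $\sigma^i(b_{v_0}(f_0))$, $0\le i<d$, are distinct.
\item For almost all $p$ and all $\fp\mid p$, the only quadratic character $\xi\neq1$ of $G_K$ with $\rhobar_{f_0,\fp}\otimes\xi\cong\rhobar_{f_0,\fp}$ is $\epsilon|_{G_K}$.
\end{enumerate}
\end{prop}

\pf
Let $\psi$ be the Hecke character of $L_0$ given by $\psi((x))=x^2$, and let $z$ be as in Lemma~\ref{lem:cocycle}. Define a Hecke character of $L$ by
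$$\Psi(\fv)=z_1(\Frob_\fv)\,\psi(\Nm_{L/L_0}\fv).$$
Its automorphic induction $f_0$ to $K$ is a newform of parallel weight $3$. The cocycle relation gives
\begin{equation}\label{eq:conj}
z(\gamma g\gamma^{-1})=\gamma\cdot z(g)\qquad(\gamma\in G_\QQ,\ g\in G_L).
\end{equation}
In particular $z_1(\Frob_{\bar\fv})=z_2(\Frob_\fv)$, where the bar is complex conjugation.

Let $v$ be prime to the level. If $v=\fv\bar\fv$ splits in $L$, the Frobenius eigenvalues at $v$ are $\Psi(\fv)$ and $\Psi(\bar\fv)$, with product $(z_1z_2)(\Frob_v)\Nm v^2$. If $v$ is inert, the trace is $0$ and the determinant is
$$-\Psi(v\cO_L)=-z_1(\Frob_v^2)\,\Nm v^2=-(z_1z_2)(\Frob_v)\,\Nm v^2.$$
So the nebentype is the restriction of $w=\epsilon z_1z_2$, which is a cocycle with values in $A$. Since $4\mid M$ and $\pi\circ z=\eta$, we get (a).

Let $\sigma$ be as in (b). It fixes $L_0\subset\QQ(\mu_{11})$, hence the values of $\psi$. To check (E1) we may multiply $\gamma$ by complex conjugation, and so assume $\gamma\in G_{L_0}$. Then \eqref{eq:conj} gives $\Psi(\gamma\fv)=\sigma^i(\Psi(\fv))$ for $i\equiv\kappa(\gamma)\bmod d$, and (E1) follows.

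By Chebotarev's theorem, choose a prime $\fv$ of $L$, completely split over $\QQ$ and prime to the level, such that $\zeta=(z_1/z_2)(\Frob_\fv)$ has order $M/2$. Let $v_0$ be the prime of $K$ below it. Then
$$b_{v_0}(f_0)=2+\nu+\nu^{-1},\qquad \nu=\Psi(\fv)/\Psi(\bar\fv)=\zeta\,(x/\bar x)^2,$$
where $x$ generates a split prime of $L_0$. Since $x/\bar x$ is not a root of unity, $\sigma^i\nu\neq\nu^{-1}$ for all $i$. So $\sigma^i$ fixes $b_{v_0}(f_0)$ only if it fixes $\zeta$. This is impossible for $0<i<d$, because then $0<u^i-1<M/2$. This proves (b).

For almost all $p$ we have $\nu^2\not\equiv1\bmod\fp$. Then $\rhobar_{f_0,\fp}|_{G_L}$ is a sum of two characters whose ratio has order greater than $2$. A quadratic character preserving this sum is trivial on $G_L$, which gives (c).
\qed

\section{Removing complex multiplication}

We now raise the level at primes of the kind introduced by Taylor and Wiles~\cite{TW}. The next proposition is the rank one case of their freeness argument, in the quaternionic form found in \cite{Ta2}, \S\S1--2, and \cite{Ge}. The idea of controlling a lift by making it unique also appears in work of Khare and Ramakrishna~\cite{KR}.

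Let $f_0$ be a newform of weight $k$ and level $\fn$ over a totally real field $K$. If $[K:\QQ]$ is even, put $K'=K$. Otherwise put $K'=K(\sqrt e)$, where $e\equiv1\bmod4$ is a prime number coprime to~$\fn$.

\begin{prop}\label{prop:unique}
For almost all $p$ and all maximal ideals $\fp\mid p$ of $\Zbar$ the following holds. Let $Q$ be a finite set of primes $v\nmid\fn$ of $K$ which split completely in $K'$, satisfy $\Nm v\equiv1\bmod p$, and are such that $\rhobar_{f_0,\fp}(\Frob_v)$ has eigenvalues $1$ and $-1$. For $v\in Q$ let $\chi_v:I_v\to\mu_p$ be a nontrivial character.

Then there is exactly one newform $f$ over $K$ such that
\begin{enumerate}[(i)]
\item $f$ has the same weight and nebentype as $f_0$, and $\rhobar_{f,\fp}\cong\rhobar_{f_0,\fp}$;
\item the level of $f$ divides $\fn\prod_{v\in Q}v^2$;
\item for $v\in Q$ we have $\rho_{f,\fp}|_{G_v}\cong\alpha_v\oplus\beta_v$ with $\alpha_v\equiv1\bmod\fp$ and $\alpha_v|_{I_v}=\chi_v$.
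\end{enumerate}
\end{prop}

\pf
Suppose first that $[K:\QQ]$ is even. Take $p>3$, unramified in $K$ and prime to $\fn$. There are only finitely many newforms of weight $k$ and level dividing $\fn$. So for large $p$ the form $f_0$ is the only one among them with residual representation $\rhobar_{f_0,\fp}$.

Let $D$ be the totally definite quaternion algebra over $K$ that is split at all finite places. Let $\cO$ be a sufficiently large $\fp$-adic ring of integers, with uniformizer $\varpi$. Let $U$ be the subgroup of $U_1(\fn)$ consisting of the matrices that are upper triangular modulo every $v\in Q$. By local class field theory we regard $\chi_v$ as a character of the multiplicative group of the residue field. Let $\chi$ be the character of $U$ whose component at $v\in Q$ sends $\left(\begin{smallmatrix}x&*\\ *&y\end{smallmatrix}\right)$ to $\chi_v(x/y)$.

For $\chi'\in\{1,\chi\}$ let $S(\chi')$ be the finite free $\cO$-module of automorphic forms on $D^\times$ with the weight and central character of $f_0$ on which $U$ acts through $\chi'$. Write $Z$ for the finite id\`eles of $K$. Then $S(\chi')$ is a direct sum, over finitely many double cosets, of the invariants of the coefficient module under the finite groups $(g^{-1}D^\times g\cap UZ)/K^\times$. These groups have order prime to $p$, because $[K(\mu_p):K]>2$. Taking invariants therefore commutes with reduction. As $\chi\equiv1\bmod\varpi$, we get
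$$S(\chi)/\varpi\cong S(1)/\varpi,$$
compatibly with the Hecke operators $T_v$ ($v\nmid\fn p$, $v\notin Q$) and $U_v$ ($v\in Q$). Let $\fm$ be the ideal generated by $\varpi$, the $T_v-a_v(f_0)$ and the $U_v-1$. Then $S(\chi)_\fm$ and $S(1)_\fm$ have the same rank. By the Jacquet--Langlands correspondence, each rank is a sum of contributions of newforms $f$ satisfying (i).

A form contributing to $S(1)_\fm$ has an Iwahori-fixed vector at each $v\in Q$. It is not special at $v$, for otherwise the two Frobenius eigenvalues would have ratio $\Nm v^{\pm1}\equiv1\bmod \fp$. So its level divides $\fn$, and it equals $f_0$. On the two-dimensional space of Iwahori-fixed vectors of $f_0$ at $v$, the eigenvalues of $U_v$ are congruent to $1$ and $-1$. Hence $S(1)_\fm$ has rank one, and so does $S(\chi)_\fm$.

A form contributes to $S(\chi)$ only if its component at each $v\in Q$ is a principal series whose characters restrict to $\chi_v$ and $\chi_v^{-1}$ on the units. These two characters are distinct, so the $\chi$-eigenspace at $v$ is a line. On it, $U_v$ acts by the Frobenius eigenvalue of the summand of $\rho_{f,\fp}|_{G_v}$ with inertial character $\chi_v$. (With the opposite normalization of class field theory, replace $\chi$ by $\chi^{-1}$.) So the forms contributing to $S(\chi)_\fm$ are precisely those satisfying (i)--(iii), and there is exactly one.

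Now let $[K:\QQ]$ be odd, and let $\xi$ be the character of $K'/K$. The base change $f_0'$ of $f_0$ to $K'$ is cuspidal, as $K'$ is totally real, and has level $\fn\cO_{K'}$. For large $p$ its residual representation is absolutely irreducible (\cite{Di}, Proposition~0.1). Apply the even case to $f_0'$, the primes above $Q$ and the same characters $\chi_v$. By uniqueness the resulting form $f'$ is invariant under $\Gal(K'/K)$. By \cite{La} it is the base change of exactly two newforms, $f$ and $f\otimes\xi$. By irreducibility over $K'$, exactly one of them, say $f$, has residual representation $\rhobar_{f_0,\fp}$.

The character $\omega_f/\omega_{f_0}\in\{1,\xi\}$ is trivial modulo $\fp$, hence trivial. At primes above $e$, inertia acts in $\rho_{f,\fp}$ through a group of order at most $2$ and trivially modulo $\fp$, hence trivially. At all other primes $K'/K$ is unramified, so base change preserves conductor exponents. Since the primes of $Q$ split, $f$ satisfies (i)--(iii). Conversely, any form satisfying (i)--(iii) has base change $f'$, and therefore equals $f$.
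\qed

\begin{thm}\label{thm:forms}
In the setting of Section~\ref{sec:cm}, there is one element $\sigma\in G_\QQ$, acting on $\mu_{2M_0}$ as the $u$-th power, with the following property. For every $d\mid n$ and every admissible $(\eta,\kappa):G_\QQ\to\ZZ/2\times\ZZ/d$ there is a $(\sigma,\kappa)$-equivariant newform of weight $3$ without CM whose nebentype is as in Proposition~\ref{prop:cm}(a).
\end{thm}

\pf
For each of the finitely many admissible pairs, take $f_0$ and $v_0$ from Proposition~\ref{prop:cm}. Also take a finite Galois extension $\Omega/\QQ$ containing $K'$, $L$ and the field cut out by $\omega_{f_0}$. Choose a prime $p\equiv u\bmod2M_0$ and $\fp\mid p$, with $p$ so large that for every pair
\begin{itemize}
\item Propositions~\ref{prop:cm}(c) and~\ref{prop:unique} apply,
\item $p$ is unramified in $\Omega$ and prime to $v_0$, and
\item distinct Galois conjugates of $b_{v_0}(f_0)$ remain distinct modulo $\fp$.
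\end{itemize}
Let $\sigma$ be a Frobenius element in the decomposition group of $\fp$ that acts trivially on $\mu_p$. It exists because $\QQ_p(\mu_p)/\QQ_p$ is totally ramified. It acts on $\mu_{2M_0}$ as the $u$-th power.

Now fix a pair. Since $\Omega\cap\QQ(\mu_p)=\QQ$, there is a prime $q\equiv1\bmod p$, coprime to the level $\fn$ of $f_0$, whose Frobenius class in $\Omega$ is that of complex conjugation. Let $Q$ be the set of all primes of $K$ above $q$. Each $v\in Q$ has norm $q$, splits completely in $K'$, is inert in $L$, and satisfies $\omega_{f_0}(v)=-1$. The characteristic polynomial of $\Frob_v$ is therefore $X^2-q^2\equiv X^2-1\bmod\fp$. As $K_v=\QQ_q$, we may take for all $\chi_v$ the same character of order $p$ of the inertia group of $\QQ_q$. Let $f$ be the form given by Proposition~\ref{prop:unique}. It has the same nebentype as $f_0$.

Let $\gamma\in G_\QQ$ and $i\equiv\kappa(\gamma)\bmod d$. For a newform $g$ over $K$ define $g^*$ by $a_{\gamma v}(g^*)=\sigma^i(a_v(g))$. As $\sigma$ lies in the decomposition group of $\fp$, the representation $\rho_{g^*,\fp}$ is isomorphic to $h\mapsto\sigma^i(\rho_{g,\fp}(\gamma^{-1}h\gamma))$. We have $f_0^*=f_0$ by Proposition~\ref{prop:cm}(b), and in particular $\gamma\fn=\fn$. Moreover, $\gamma$ permutes the pairs $(v,\chi_v)$ and $\sigma$ fixes the values of $\chi_v$. So $f^*$ satisfies conditions (i)--(iii) of Proposition~\ref{prop:unique}, and $f^*=f$. This is (E1).

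The prime $v_0$ splits in $L$, so it is not in $Q$. Hence $\sigma^i(b_{v_0}(f))\equiv\sigma^i(b_{v_0}(f_0))\bmod\fp$ for all~$i$. The right hand sides are distinct modulo $\fp$ for $0\le i<d$. Together with (E1), this gives (E2).

Finally, suppose that $\rho_{f,\fp}\cong\rho_{f,\fp}\otimes\xi$ with $\xi\ne1$. Then $\xi=\epsilon|_{G_K}$ by Proposition~\ref{prop:cm}(c). At $v\in Q$ this character is unramified and nontrivial, so $\alpha_v\xi=\beta_v$. But $\alpha_v$ and $\beta_v$ restrict to the distinct characters $\chi_v$ and $\chi_v^{-1}$ on $I_v$. Hence $f$ has no CM.
\qed

\section{Galois groups over the rationals}

\noindent{\bf Proof of Theorem~\ref{thm:main}(a).}
Take $\sigma$ and the finitely many forms $f$ of Theorem~\ref{thm:forms}. Let $F$ be the compositum of $\QQ(\mu_{2M_0})$ and their fields $\QQ_f$. By Lemma~\ref{lem:density}, $\cP(F,\sigma)$ has positive density. Let $\ell$ be a large prime in this set. For every $d\mid n$ and every admissible pair, Proposition~\ref{prop:descent} provides a homomorphism
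\begin{equation}\label{eq:r}
r:G_\QQ\to\PGaL_2(\FF_{\ell^d})\quad\text{with}\quad r(G_\QQ)\supseteq\PSL_2(\FF_{\ell^d})\quad\text{and}\quad\out\circ r=(\eta,\kappa).
\end{equation}

Let $G$ be a subgroup of $\PGaL_2(\FF_{\ell^n})$ and put $G_0=G\cap\PGL_2(\FF_{\ell^n})$, so that $G/G_0$ is cyclic. By Dickson's classification there are three cases.

If $G_0$ is solvable, so is $G$, and Shafarevich's theorem applies (\cite{NSW}, (9.6.1)).

Suppose that $G_0\cong A_5$, and put $C=G/G_0$. Then $G$ embeds in $\mathrm{Aut}(A_5)\times C=S_5\times C$. It is either $A_5\times C$ or the fibre product of $S_5$ and $C$ over $\{\pm1\}$. So it suffices to find, for each $\Delta\in\QQ^\times$, a quintic whose Galois group contains $A_5$ and whose discriminant is $\Delta$ modulo squares. The polynomial $X^5+5sX+4s$ has Galois group $S_5$ over $\Qbar(s)$ and discriminant $4^45^5s^4(s+1)$. We substitute $s=5\Delta T^2-1$ and apply Hilbert's irreducibility theorem.

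In the remaining case we may assume, after conjugation, that $G_0$ is $S=\PSL_2(\FF_{\ell^d})$ or $\PGL_2(\FF_{\ell^d})$ for some $d\mid n$. Then $G$ lies between $S$ and the normalizer of $S$, which is
$$\mathcal{N}=\PGL_2(\FF_{\ell^d})\rtimes\ZZ/n\ \cong\ \PGaL_2(\FF_{\ell^d})\times_{\ZZ/d}\ZZ/n.$$
So $G$ is the preimage of a subgroup $H$ of $\mathcal{N}/S=\ZZ/2\times\ZZ/n$. Either $H$ is generated by an element $(0,a)$ or $(1,a)$, or $H=\ZZ/2\times\langle a\rangle$. Accordingly, $H$ is the image of $(\eta,a\iota\bmod n)$, with $\eta$ equal to $0$, $\iota\bmod2$ or $\iota'\bmod2$. Take $r$ as in \eqref{eq:r} for the admissible pair $(\eta,a\iota\bmod d)$, and consider
$$(r,\ a\iota\bmod n):G_\QQ\to\mathcal{N}.$$
Its image maps onto $H$. It contains $S$, because $S$ is perfect and $a\iota$ kills commutators. Hence the image is $G$.
\qed

\noindent{\bf Proof of Theorem~\ref{thm:main}(b).}
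Write $n=2^em$ with $m$ odd. If $e=0$, put $q=1$. Otherwise let $q$ be the least prime congruent to $1$ modulo $2^{e+2}$. Let $R$ be the product of the primes dividing $mq$, and put
$$N=16\,mR^2,\qquad M=4\,mR.$$
We choose $\chi$ and $u$ prime by prime. Let $p\mid R$ and $p^s\,\|\,mR$, so that $p^{s-1}\,\|\,m$ and $p^{s+1}\,\|\,N$.
\begin{itemize}
\item If $p\ne q$, let $\chi_p$ have conductor $p^{s+1}$ and order $p^s$, and let $u$ have order $p^{s-1}$ modulo $p^s$.
\item If $p=q$, let $\chi_q$ have conductor $q^{s+1}$ and order $4q^s$, and let $u$ have order $2^eq^{s-1}$ modulo $q^s$.
\item Let $\chi_2$ have conductor $16$ and order $4$, with the parity that makes $\chi$ odd, and let $u\equiv1\bmod8$.
\end{itemize}
Then $\chi$ has conductor $N$ and order $M$, the order of $u$ modulo $M$ is $n$, and $u^n\equiv1\bmod2M$. No power of $u$ is $-1$ modulo the order of a component of $\chi$: in the first case $u\equiv1\bmod p$, and in the other two cases that order is divisible by $4$.

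Take $k=3$. By \eqref{eq:dim} we have $0<D<4mR\prod_{p\mid R}(p+1)$. Also $\varphi(2M)=4m\prod_{p\mid R}(p-1)$. Therefore
$$\varphi(2M)\,D<16\,m^2R^3\le16\,m^5q^3.$$
By Proposition~\ref{prop:primitive}(i), the lower density is at least $1/(16m^5q^3)$. For odd $n$ this is $1/(16n^5)$. In general we use that the least prime in a reduced residue class modulo $2^j$ is at most $2^{(12/5+o(1))j}$ (see \cite{Ch}). Thus $q^3\ll2^{8e}$, and $m^5q^3\ll n^8$.
\qed

\noindent{\bf Proof of Theorem~\ref{thm:main}(c).}
Let $E$ be the largest power of $2$ dividing $4n$. It is also the largest power of $2$ dividing $q-1$. Let $\chi$ be a character of conductor $N=q^2$ and order $M=Eq$. It is odd, since it is faithful on the $2$-Sylow subgroup of $(\ZZ/q^2)^\times$. Take $k=13$. By \eqref{eq:dim}, $D=q^2+q-1$, which is odd.

Let $u$ have order $n$ modulo $q$. If $G=\PSL_2$, take $u\equiv1\bmod2E$. If $G=\PGL_2$, take $u\equiv5\bmod2E$; note that $E$ is the exact power of $2$ dividing $5^n-1$. In both cases $u$ has order $n$ modulo $M$, and no power of $u$ is $-1$ modulo $M$ because $u\equiv1\bmod4$. So case (i), respectively case (ii), of Proposition~\ref{prop:primitive} applies. We have
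$$\varphi(2M)\,D=E\,(q-1)(q^2+q-1)<4nq^3,$$
which gives the stated density. By Linnik's theorem with the exponent of Xylouris \cite{Xy}, the least prime $q\equiv1+4n\bmod8n$ is $\ll n^5$. This gives the last assertion.
\qed

\begin{rem}\label{rem:open}
One expects the groups in Theorem~\ref{thm:main} to occur for all primes $\ell$. To reach even density one by this method, one would need some independence between the coefficient fields of infinitely many newforms without CM. Maeda's conjecture supplies this in~\cite{Wi}, and we have no unconditional substitute. We also give no explicit density in part (a), and we do not remove the last auxiliary prime in part (c).
\end{rem}

\begin{thebibliography}{ADSW}
\itemsep=0cm

\bibitem[ADSW]{ADSW} S.~Arias-de-Reyna, L.~Dieulefait, S.~W.~Shin, G.~Wiese.
{\it Compatible systems of symplectic Galois representations and the inverse Galois problem III.}
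Math.\ Ann.\ {\bf 361} (2015), 909--925.

\bibitem[B+]{B+} R.~van Bommel, E.~Costa, N.~D.~Elkies, T.~Keller, S.~Schiavone, J.~Voight.
{\it The constructive inverse Galois problem via Hilbert modular forms: realizing the transitive group 17T7.}
arXiv:2411.07857.

\bibitem[Ca]{Ca} H.~Carayol.
{\it Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert.}
Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ {\bf 19} (1986), 409--468.

\bibitem[Ch]{Ch} M.-C.~Chang.
{\it Short character sums for composite moduli.}
J.\ Anal.\ Math.\ {\bf 123} (2014), 1--33.

\bibitem[CO]{CO} H.~Cohen, J.~Oesterl\'e.
{\it Dimensions des espaces de formes modulaires.}
Lecture Notes in Math.\ {\bf 627}, Springer, 1977, 69--78.

\bibitem[De1]{De1} L.~Demb\'el\'e.
{\it A non-solvable Galois extension of $\QQ$ ramified at $2$ only.}
C.\ R.\ Math.\ Acad.\ Sci.\ Paris {\bf 347} (2009), 111--116.

\bibitem[De2]{De2} L.~Demb\'el\'e.
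{\it Compatibility between base change and Hecke orbits of Hilbert newforms.}
arXiv:1711.05181.

\bibitem[DV]{DV} L.~Dieulefait, N.~Vila.
{\it Projective linear groups as Galois groups over $\QQ$ via modular representations.}
J.\ Symbolic Comput.\ {\bf 30} (2000), 799--810.

\bibitem[DW]{DW} L.~Dieulefait, G.~Wiese.
{\it On modular forms and the inverse Galois problem.}
Trans.\ Amer.\ Math.\ Soc.\ {\bf 363} (2011), 4569--4584.

\bibitem[Di]{Di} M.~Dimitrov.
{\it Galois representations modulo $p$ and cohomology of Hilbert modular varieties.}
Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ {\bf 38} (2005), 505--551.

\bibitem[Ge]{Ge} T.~Gee.
{\it Modularity lifting theorems.}
Essent.\ Number Theory {\bf 1} (2022), 73--126.

\bibitem[KR]{KR} C.~Khare, R.~Ramakrishna.
{\it Finiteness of Selmer groups and deformation rings.}
Invent.\ Math.\ {\bf 154} (2003), 179--198.

\bibitem[La]{La} R.~P.~Langlands.
{\it Base Change for $\GL(2)$.}
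Annals of Math.\ Studies {\bf 96}, Princeton, 1980.

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt, K.~Wingberg.
{\it Cohomology of Number Fields.}
Second edition, Springer, 2008.

\bibitem[Ri]{Ri} K.~A.~Ribet.
{\it On $l$-adic representations attached to modular forms II.}
Glasgow Math.\ J.\ {\bf 27} (1985), 185--194.

\bibitem[Sh]{Sh} G.~Shimura.
{\it The special values of the zeta functions associated with Hilbert modular forms.}
Duke Math.\ J.\ {\bf 45} (1978), 637--679.

\bibitem[Ta1]{Ta1} R.~Taylor.
{\it On Galois representations associated to Hilbert modular forms.}
Invent.\ Math.\ {\bf 98} (1989), 265--280.

\bibitem[Ta2]{Ta2} R.~Taylor.
{\it On the meromorphic continuation of degree two $L$-functions.}
Doc.\ Math., Extra Volume Coates (2006), 729--779.

\bibitem[TW]{TW} R.~Taylor, A.~Wiles.
{\it Ring-theoretic properties of certain Hecke algebras.}
Ann.\ of Math.\ {\bf 141} (1995), 553--572.

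\bibitem[Wi]{Wi} G.~Wiese.
{\it An application of Maeda's conjecture to the inverse Galois problem.}
Math.\ Res.\ Lett.\ {\bf 20} (2013), 985--993.

\bibitem[Xy]{Xy} T.~Xylouris.
{\it Linniks Konstante ist kleiner als $5$.}
Chebyshevski\u{\i} Sb.\ {\bf 19} (2018), no.~3, 80--94.

\bibitem[Zy1]{Zy1} D.~Zywina.
{\it The inverse Galois problem for $\PSL_2(\FF_p)$.}
Duke Math.\ J.\ {\bf 164} (2015), 2253--2292.

\bibitem[Zy2]{Zy2} D.~Zywina.
{\it Modular forms and some cases of the inverse Galois problem.}
arXiv:1508.07916.

\end{thebibliography}
\end{document}
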